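\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[in]{fullpage}
\usepackage{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheoremstyle{para}{9pt}{3pt}{}{}{\bfseries}{}{.5em}{\thmnumber{#2.}\thmnote{ #3.}}
\theoremstyle{para}
\newtheorem{pp}[subsection]{}
\numberwithin{equation}{subsection}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
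\newcommand{\res}{\mathrm{res}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\inv}{inv}

\begin{document}

\title{The Kramer--Tunnell formula for principally polarized abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Kramer--Tunnell formula expresses the root number of an elliptic curve over a quadratic extension of a local field through a norm index and the discriminant. We define a discriminant for principally polarized abelian varieties and prove the same formula in every dimension, over every local field, and for every reduction type. We also prove the $2$-parity conjecture for all abelian varieties over number fields after any quadratic extension. The main step is to single out one of the two families of Lagrangians in local $2$-adic Galois cohomology, and to show that the root number decides whether the Bloch--Kato subspace belongs to it.
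\end{abstract}

\maketitle

\section{Introduction}

\begin{pp}[The Kramer--Tunnell formula]
Fix a local field $K$ and a separable quadratic field extension $L/K$ with character $\chi$. An elliptic curve $E$ over $K$ of discriminant $\Delta$ satisfies
\[
w(E_L)=\chi(\Delta)\cdot(-1)^{\dim_{\bF_2}(E(K)/\Norm_{L/K}E(L))}.
\]
This was conjectured, and proved in most cases, by Kramer and Tunnell \cite{KT82}. The proof was finished by T.~and V.~Dokchitser \cite{DD11} in characteristic $0$ and by \v{C}esnavi\v{c}ius and Imai \cite{CI16} in characteristic $2$. Our purpose is to remove the restriction to dimension $1$.
\end{pp}

\begin{pp}[Known cases in higher dimension]
Morgan \cite{Mor23} conjectured a version of the formula for Jacobians of hyperelliptic curves in characteristic different from $2$. He proved it over $\bR$, in odd residue characteristic if $L/K$ is unramified or the reduction is semistable, and in certain semistable $2$-adic cases. For a general principally polarized abelian variety over a number field, he wrote the parity of the $2^\infty$-Selmer rank over a quadratic extension as a sum of local terms \cite{Mor19}, without comparing these with root numbers. A different local identity, for Richelot isogenies of semistable genus $2$ Jacobians, is due to Dokchitser--Maistret \cite{DM23} and Gehrunger \cite{Geh26}.
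\end{pp}

\begin{pp}[The discriminant]\label{disc}
Let $(A,\lambda)$ be a principally polarized abelian variety, $\omega$ the line of its invariant forms of top degree, and $\cP$ the Poincar\'e bundle on $A\times A$. Let $X$ be the $A$-torsor of rigidified line bundles $P$ on $A$ that induce $\lambda$. Put $\ov P=[-1]^*P$ and $\Theta_P=H^0(A,P)^{-1}$, and define a line bundle $\cN$ on $X\times X$ by
\[
\cN_{P,P'}=\Theta_P^{2}\otimes\Theta_{P'}^{2}\otimes\cP_{P-P',\,P-P'}^{-1}\otimes\omega^{-2}.
\]
In \S\ref{mu} we construct a canonical trivialization $\mu$ of $\cN_{P,P'}\otimes\cN_{P,\ov{P'}}$.

Let $\tau$ generate $\Gal(L/K)$. By \cite[Lemma 1]{PS99}, applied to $A$ and to its quadratic twist, there are $P\in X(K)$ and $P'\in X(L)$ with $\tau P'=\ov{P'}$. For a nonzero $n\in\cN_{P,P'}$, set
\[
\Delta=\mu(n\otimes\tau n)\in K^\times.
\]
Changing $n$ multiplies $\Delta$ by a norm from $L$. For an elliptic curve, the choice $P=P'=\cO(0)$ gives the usual discriminant. If $\operatorname{char}K\ne2$, $P=P'$, and $n$ is $K$-rational, then $K(\sqrt\Delta)$ is cut out by the character $\sigma\mapsto(-1)^{\dim A[2]^\sigma}$ (Lemma \ref{dickson}).
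\end{pp}

\begin{thm}[Theorem \ref{main}]\label{A}
For every local field $K$, every separable quadratic field extension $L/K$, every principally polarized abelian variety $A$ over $K$, and every choice of $P$ and $P'$,
\begin{equation}\label{KT}\tag{$\bigstar$}
w(A_L)=\chi(\Delta)\cdot(-1)^{\dim_{\bF_2}(A(K)/\Norm_{L/K}A(L))}.
\end{equation}
\end{thm}

In particular, $\chi(\Delta)$ is independent of all choices. In characteristic $0$, Theorem \ref{local} gives a cohomological formula for $w(A_L)$ that needs no principal polarization. It has the following global consequence, in which $\rk_2$ is the corank of the $2^\infty$-Selmer group.

\begin{thm}[Theorem \ref{parity}]\label{B}
For every abelian variety $A$ over a number field $F$ and every quadratic extension $L/F$, one has $(-1)^{\rk_2(A/L)}=w(A_L)$.
\end{thm}

\begin{pp}[The method of proof: moving the Hodge filtration]
For a symplectic $2$-adic representation $V$ of $G_K$, the space $H^1(L,V)$ is quadratic, so its Lagrangians fall into two families. In \S\ref{ori} we label these families, continuously in families of \'etale $(\varphi,\Gamma)$-modules. The label $\kappa(V)$ of $H^1_f(L,V)$ is the local term in a formula for Selmer parity. In \S\ref{roots} we use the stacks of Emerton and Gee to show that $\kappa(V)$ does not change when the Hodge filtration moves. An induction theorem then reduces its computation to dimension $2$. In \S\ref{glob} we deduce \eqref{KT} for abelian varieties defined over number fields. The general case follows in \S\ref{approx} by approximation; as in \cite{CI16}, positive characteristic is reached through Deligne's theory of close local fields.

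Reading Selmer parity from the relative position of local Lagrangians is an idea of Mazur and Rubin \cite{MR07}. Such positions have been compared with root numbers by Nekov\'a\v{r} \cite{Nek15} and, for rank $2$ representations of $G_{\bQ_p}$, by Burungale, Kobayashi, Nakamura, and Ota \cite{BKNO25}. Our quadratic forms are of the kind studied by Zarhin and by Poonen and Rains \cite{PR12}.
\end{pp}

\begin{pp}[Global input]
Our proof is not purely local. Following the strategy of \cite{DD11}, we settle the $2$-dimensional case with Hilbert modular forms, and \S\ref{glob} is global as well. The introduction of \cite{Geh26} reports announcements on the finiteness of Shafarevich--Tate groups, the rank formula, and the functional equation. If all are correct, they would also imply Theorem \ref{B}. We use none of them.
\end{pp}

\begin{pp}[Notation and conventions]
We write $G_K$ and $W_K$ for the Galois and Weil groups, $h^i=\dim H^i$, and $W^*=W^\vee(1)$. A \emph{symplectic} object carries a perfect alternating pairing with values in the Tate twist of the unit object. A \emph{refinement} of such a pairing in characteristic $2$ is a quadratic form whose polar form it is. A group preserving a refinement has the \emph{Dickson character} $\sigma\mapsto\rk(\sigma-1)\bmod 2$. Hilbert symbols $(\ ,\ )$ take values in $\bZ/2$. We fix an isomorphism $\ov\bQ_2\simeq\bC$. Representations over $\ov\bQ_2$ are realized over a finite extension of $\bQ_2$, enlarged as needed, with ring of integers $\cO$, uniformizer $\varpi$, and residue field $k$.
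\end{pp}

\section{Orientations of local Galois cohomology}\label{ori}

In \S\S\ref{ori}--\ref{roots}, $K$ is a local field of characteristic $0$ and $L$ is a quadratic \'etale $K$-algebra, possibly split, with character $\chi$. Set $d_K=[K:\bQ_2]$ if $K$ is $2$-adic, $d_K=[K:\bR]$ if $K$ is archimedean, and $d_K=0$ otherwise. For a representation $N$ of $G_K$ over $k$, the Euler characteristic formula (or inspection, in the archimedean case) gives
\begin{equation}\label{EP}\tag{$\dagger$}
h^1(K,N)-h^0(K,N)-h^0(K,N^*)\equiv d_K\dim N\pmod 2.
\end{equation}

\begin{pp}[Families]
A \emph{coefficient ring} $R$ is a quotient of some $\bZ_2\langle x_1,\dots,x_m\rangle$. Closed points of $\Spec R$ have finite residue fields. Every nonempty constructible subset contains a \emph{classical} point, that is, one whose residue field is finite or finite over $\bQ_2$.

A \emph{family} over $R$ is either a finite projective $R$-module with a continuous action of $G_K$ or, for $2$-adic $K$, a projective \'etale $(\varphi,\Gamma)$-module with $R$-coefficients in the sense of \cite{EG23}. The two notions are equivalent if $R$ is finite over $\bZ_2$. In either case a family is a module with semilinear operators over a ring $\bB$, which is $R$ or $\mathbf A_{K,R}$.

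The continuous, respectively Herr, cohomology of a family $W$ is computed by a complex $C(W)$ of finite projective $R$-modules in degrees $\ge0$, compatibly with change of coefficient ring. For nonarchimedean $K$ it may be taken in degrees $0,1,2$; see \cite[\S1]{Pot13} and \cite[Thm.~5.1.22]{EG23}. For $K=\bR$ we use the periodic complex with differentials $c-1$ and $c+1$, where $c$ is complex conjugation. For a field-valued point $y$ of $\Spec R$, we set $H^i(W_y)=H^i(C(W)_y)$.
\end{pp}

\begin{pp}[Heisenberg families]
A \emph{Heisenberg family} is a symplectic family $W$ together with a central extension of $\bB$-group schemes $1\to\bB(1)\to H\to W\to1$, equipped with compatible actions of the operators and of scalars. We require that, Zariski locally on $\bB$, one has $H=W\times\bB(1)$ with
\[
(w,z)(w',z')=(w+w',z+z'+\beta(w,w')),\qquad r\cdot(w,z)=(rw,r^2z),
\]
for a bilinear $\beta$ such that $\beta(w,w')-\beta(w',w)=\langle w,w'\rangle$.

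The connecting map and the local invariant define
\[
Q\colon H^1(W)\to H^2(R(1))\to R.
\]
In the Herr complex, the connecting map sends a cocycle $(a,b)$ to $\wt a\,\varphi(\wt b)\,\gamma(\wt a)^{-1}\,\wt b^{-1}$, where the tildes denote lifts to $H$. For $R$ finite over $\bZ_2$ the two constructions agree, since both compute the connecting map for $\varphi^{\mathbb N}\times G_K$ over the completed maximal unramified extension of $\mathbf A_K$. One has $Q(ra)=r^2Q(a)$, and the polar form of $Q$ is the cup product up to sign \cite[Prop.~2.9]{PR12}. Since $Q$ is functorial in $R$, evaluation on the universal cocycle shows that it is a homogeneous polynomial function of degree $2$ on the linear $R$-scheme $Z^1=\ker(d^1\colon C^1\to C^2)$, invariant under translation by coboundaries. Such a function is determined by its values on finite $R$-algebras.
\end{pp}

\begin{pp}[Orientations]\label{charts}
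Let $W$ be a Heisenberg family. The function $y\mapsto\rk d^0_y-\rk d^1_y$ is locally constant on $\Spec R$. Indeed, for nonarchimedean $K$, duality gives $h^0=h^2$ at classical points and hence at all points. For $K=\bR$, the maps $c-1$ and $-(c+1)$ are adjoint.

Near a closed point $x$, remove contractible summands of $C(W)$ so that $d^0$, $d^1$, and $d^2$ vanish at $x$. Extend $Q$ in any way to a quadratic form $\wt Q$ on $C^1$. By duality at $x$, the form $\wt Q$ is nondegenerate of even rank near $x$. At every nearby $y$, the coboundaries $B^1_y$ are isotropic and orthogonal to $Z^1_y$. As $\rk d^0_y=\rk d^1_y$, we get $Z^1_y=(B^1_y)^\perp$. Thus the Lagrangians of $H^1(W_y)$, meaning the subspaces of half the dimension on which $Q$ vanishes, correspond to those Lagrangians of $C^1_y$ that contain $B^1_y$.

Let $\cL(W)$ be the scheme of subbundles of $C^1$ that contain $d^0C^0$, are killed by $d^1$ and $Q$, and give Lagrangians in the spaces $H^1(W_y)$. It does not depend on the choice of $C(W)$, and it is proper and surjective over $\Spec R$. For two Lagrangian subbundles of a nondegenerate quadratic bundle, the parity of the dimension of the intersection is locally constant, in all characteristics \cite[XII, \S\S1--2]{SGA7}. Therefore $\dim\Lambda/(\Lambda\cap\Lambda')\bmod2$ is locally constant on $\cL(W)\times_R\cL(W)$.

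An \emph{orientation} of $W$ is a locally constant function $o\colon\cL(W)\to\bZ/2$ such that, in every geometric fiber,
\[
o(\Lambda)-o(\Lambda')=\dim\Lambda/(\Lambda\cap\Lambda').
\]
We use the same term for a finite collection of families $W_i$, with $\cL(W)$ replaced by $\prod\cL(W_i)$ and $\Lambda=\bigoplus\Lambda_i$. Two properties will be used throughout.
\begin{enumerate}[label=(\roman*)]
\item Two orientations differ by a locally constant function on $\Spec R$, because $\cL(W)\to\Spec R$ is closed and surjective.
\item An orientation of $W/2W$ extends uniquely to $W$. Indeed, $\cL(W)$ and $\cL(W)\times_R\cL(W)$ are proper over the $2$-adically complete ring $R$, so they have the same connected components as their reductions modulo $2$.
\end{enumerate}
\end{pp}

\begin{lem}\label{inj}
Let $W_i$ be finitely many Heisenberg families over $R$, possibly for different local fields, and put $C=\bigoplus C(W_i)$ and $Q=\sum Q_i$. Let $f\colon C'\to C$ be a map from a complex of finite projective modules in degrees $\ge0$, such that $Q\circ f$ vanishes on the scheme of $1$-cocycles of $C'$. Suppose that, at a closed point $x$, the maps $H^1(f_x)$ and $H^2(f_x)$ are injective and the first has Lagrangian image. Then
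\begin{equation}\label{of}
o_f(\Lambda)=\dim\{a\in H^1(C'_y):f(a)\in\Lambda\}-h^0(C'_y),\qquad\Lambda\subset H^1(C_y),
\end{equation}
is an orientation over a neighborhood of $x$.
\end{lem}

\begin{proof}
Make both complexes minimal at $x$, as in \S\ref{charts}. Near $x$, the modules $C'^1$ and $C'^2$ are then direct summands of $C^1$ and $C^2$. An extension $\wt Q$ of $Q$ vanishes on the scheme of cocycles in $C'^1$, so on $C'^1$ it equals $h(a,da)$ for a bilinear form $h$ on $C'^1\times C'^2$. Extend $h$ to $C^1\times C^2$ and subtract $h(a,da)$ from $\wt Q$. For this new extension of $Q$, the module $C'^1$ is a Lagrangian subbundle of $C^1$.

Let $\wt\Lambda\subset C^1_y$ be the preimage of $\Lambda$. Then $\Lambda\mapsto\dim(\wt\Lambda\cap C'^1_y)$ is an orientation. This intersection consists of the cocycles of $C'_y$ whose class maps into $\Lambda$, so its dimension is $o_f(\Lambda)+\rk C'^0$.
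\end{proof}

\begin{pp}[Degeneration along a Lagrangian]\label{rees}
A \emph{split Lagrangian} of a Heisenberg family $W$ is a subfamily $N=N^\perp$ that is a direct summand as a module, together with a homomorphic section $N\to H$ that respects operators and scalars.

Locally on $\bB$ there are then coordinates $H=N\times N^*\times\bB(1)$ in which $\beta((n,\xi),(n',\xi'))=\langle n,\xi'\rangle$ and the section is $n\mapsto(n,0,0)$. To see this, choose a Lagrangian complement to $N$. Adding a quadratic form to the last coordinate brings $\beta$ to the stated shape, up to a symmetric form on $N^*$. That form is removed by replacing the complement with the graph of a symmetric map.

In these coordinates, transition maps and operators are composites of maps that are linear in each factor and of maps
\[
(n,\xi,z)\mapsto(n+b\xi,\ \xi,\ z+q(\xi)),
\]
where $q$ is a quadratic form on $N^*$ with polar form $b$. Replacing every $q$ by $uq$ gives a Heisenberg family $W^\sharp$ over $R\langle u\rangle$, again with split Lagrangian $N$. At $u=0$ it is $N\oplus N^*$. The formula $(n,\xi,z)\mapsto(n,u\xi,uz)$ defines a map from $W^\sharp$ to the base change of $W$. This map is the identity on $N$, multiplies $Q$ by $u$, and induces a quasi-isomorphism after inverting $u$.
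\end{pp}

\begin{lem}\label{split}
For a split Lagrangian $N\subset W$, the function \eqref{of} attached to $C(N)\to C(W)$ is an orientation of $W$.
\end{lem}

\begin{proof}
The section shows that $Q$ vanishes on cocycles with values in $N$. By duality, Lemma \ref{inj} applies to $N\subset W^\sharp$ at every closed point with $u=0$. So the claim holds for $W^\sharp$ over an open $\Omega\subset\Spec R\langle u\rangle$ containing $\{u=0\}$. Over $\Omega\setminus\{u=0\}$, the scheme $\cL(W^\sharp)$ and its function are pulled back from those of $W$. The claim for $W$ follows, because $\Omega\setminus\{u=0\}\to\Spec R$ is quasi-compact and faithfully flat.
\end{proof}

\begin{pp}[Induction from $L$]
Let $T$ be a symplectic family. The form $\beta((x,y),(x',y'))=\langle x,y'\rangle$ makes $T\oplus T$ a Heisenberg family, and
\[
(x,y,z)\mapsto(y,x,z-\langle x,y\rangle)
\]
is an automorphism of order $2$. Twisting by $\chi$ through it gives a Heisenberg family $\bI T$ with $H^i(K,\bI T)=H^i(L,T)$. The polar form of $Q$ is $\pm\inv_L(a\cup\tau b)$, where $\tau$ is the nontrivial automorphism of $L/K$. Lemma \ref{split} provides two kinds of orientations of $\bI T$.
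\begin{itemize}
\item If $N\subset T$ is a Lagrangian subfamily, then $\bI N$ is split by $z=0$. We obtain
\[
o_N(\Lambda)=\dim\{a\in H^1(L,N_y):a\text{ maps into }\Lambda\}-h^0(L,N_y).
\]
\item If $2R=0$ and $T$ has an invariant refinement $q$, then the diagonal $T\subset\bI T$ is split by $x\mapsto(x,x,q(x))$. We obtain
\[
o_\res(\Lambda)=\dim\{a\in H^1(K,T_y):\res_L(a)\in\Lambda\}-h^0(K,T_y).
\]
\end{itemize}
In general $T$ has neither structure. We get around this with an embedding due to Pollatsek, which Morgan used for a related purpose in \cite[\S3]{Mor19}.
\end{pp}

\begin{thm}\label{can}
To every symplectic family $T$ of rank $2g$ one can attach an orientation $\mathfrak o_T$ of $\bI T$, compatibly with isomorphisms, with change of coefficient ring, and with the equivalence between the two kinds of families, so that the following holds. If $R$ is a finite field and $T$ has an invariant refinement, with Dickson character $\delta$, then
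\begin{equation}\label{form}
\mathfrak o_T=o_\res+g\,d_K+(\chi,\delta).
\end{equation}
\end{thm}

\begin{proof}
By \S\ref{charts}(ii) we may assume that $2R=0$, so Tate twists are trivial. Over $\bF_2$ there are homomorphisms
\[
\mathrm{Sp}_{2g}\to\mathrm{SO}_{2g+1}\subset\mathrm{SO}_{2g+2}.
\]
The second group is the stabilizer of a vector $e$ on which the quadratic form is $1$. The first map is the special isogeny. Under it, $e^\perp$ is dual to the module of quadratic forms whose polar form is a multiple of the symplectic form, and $e^\perp/\langle e\rangle$ is the Frobenius twist of the standard representation.

Pushing $T$ out along these maps gives a symplectic family $\wt T$ with an invariant refinement and an invariant vector $e$. The quotient $T'=e^\perp/\langle e\rangle$ is the pullback of $T$ by the absolute Frobenius of $\bB$. This is the base change of $T$ along the Frobenius $\mathrm{Fr}_R$ of $R$: for $(\varphi,\Gamma)$-modules, the absolute Frobenius is $\varphi\otimes\mathrm{Fr}_R$, and $\varphi^*T\simeq T$. Hence $\cL(\bI T')\to\cL(\bI T)$ is a universal homeomorphism, and it suffices to orient $\bI T'$.

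Embedded diagonally, $e^\perp$ is a Lagrangian of $\wt T\perp T'$. Define
\[
\mathfrak o_T(\Lambda)=o_{e^\perp}(\wt\Lambda\oplus\Lambda)-o_\res(\wt\Lambda)+(g+1)d_K,
\qquad\Lambda\in\cL(\bI T'),\quad\wt\Lambda\in\cL(\bI\wt T).
\]
The right side is independent of $\wt\Lambda$ and is locally constant in the pair. Since $\cL(\bI\wt T)$ is proper and surjective over $R$, this is an orientation. The construction has the stated compatibilities.

Now suppose that $R=k$ and that $T$ has an invariant refinement. The refinement splits $e^\perp$ as $T'\perp ke$, so $\wt T=T'\perp U$ for a plane $U$ containing $e$. A Galois element acts on $U$ trivially or by the reflection in $e$, and its total Dickson invariant is zero. Thus $U$ is the extension of $k$ by $ke$ with class $\delta$. Take $\wt\Lambda=\Lambda\oplus\Lambda_0$, where $\Lambda_0\subset H^1(L,U)$ is the image of $H^1(L,ke)$. Then
\[
o_{e^\perp}(\wt\Lambda\oplus\Lambda)=\bigl(\tfrac12h^1(L,T')-h^0(L,T')\bigr)+\bigl(h^1(L,k)-h^0(L,k)\bigr).
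\]
The first bracket is $2gd_K$ for nonarchimedean $K$, and it is also even for archimedean $K$. By \eqref{EP}, the second is congruent to $h^0(L,k)$, hence to $\dim k\chi$, where $k\chi\subset H^1(K,k)$.

A class in $H^1(K,U)$ restricts into $\Lambda_0$ exactly when its image in $H^1(K,k)$ lies in $k\chi$. The image of $H^1(K,U)$ in $H^1(K,k)$ is $\delta^\perp$. So the long exact sequence gives
\[
o_\res(\Lambda_0)=h^1(K,k)-2+\dim(k\chi\cap\delta^\perp)\equiv d_K+\dim k\chi+(\chi,\delta).
\]
Substitution gives \eqref{form}.
\end{proof}

\begin{pp}[Lattices]\label{latt}
Let $V$ be a symplectic representation of a Galois group over $\ov\bQ_2$. It has a stable self-dual lattice $T$: choose a stable lattice $T_0$ with $\varpi T_0^*\subset T_0\subset T_0^*$, and take $T_0+\varpi^{1/2}T_0^*$.

We may also arrange that $\ov T=T/\varpi T$ is an orthogonal sum of simple modules and of modules $N\oplus N^*$ with $N$ simple and isotropic. For this, lift a symplectic basis adapted to a maximal flag of isotropic submodules of $\ov T$. Rescale it by the cocharacter defining the flag, evaluated at a sufficiently small fractional power of $\varpi$. This replaces $\ov T$ by its associated graded module. We call such a lattice \emph{reduced}.

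If $T$ is reduced and the image in $\mathrm{GL}(\ov T)$ is solvable, as it always is for local fields, then $\ov T$ has an invariant refinement. This is clear for $N\oplus N^*$. On a simple symplectic summand, the image has no nontrivial normal $2$-subgroup, so it has a nontrivial normal subgroup of odd order. That subgroup has no nonzero fixed vector. It therefore fixes exactly one refinement, which is then invariant under the whole group.
\end{pp}

\begin{prop}\label{props}
For a symplectic representation $V$ of $G_K$ over $\ov\bQ_2$, the function $\mathfrak o_V$ that $\mathfrak o_T$ induces on the Lagrangians of $H^1(L,V)$ does not depend on the self-dual lattice $T$. Moreover:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\mathfrak o_{V\perp V'}(\Lambda\oplus\Lambda')=\mathfrak o_V(\Lambda)+\mathfrak o_{V'}(\Lambda')$.
\item For $V'$ over a finite extension $K'/K$, Shapiro's isomorphism identifies $\mathfrak o_{\Ind V'}$ with $\mathfrak o_{V'}$, the latter formed for $L\otimes_KK'$.
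\item If $N\subset V$ is a Lagrangian subrepresentation, then $\mathfrak o_V=o_N$.
\item If $K$ is nonarchimedean, $L$ is split, and $\Lambda_0=\Lambda_0^\perp\subset H^1(K,V)$, then $\mathfrak o_V(\Lambda_0\oplus\Lambda_0)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Two self-dual lattices have symplectic bases $(e_i)$ and $(\varpi^{n_i}e_i)$. Over $R=\cO\langle x,y\rangle/(xy-\varpi)$, the module $\bigoplus Rx^{n_i}e_i\subset V\otimes R$ is self-dual. It is also Galois stable, since a matrix entry $a$ becomes $ax^m$, and for $m<0$ this equals $(a\varpi^m)y^{-m}$ with $a\varpi^m\in\cO$. This family specializes to the two lattices at $x=1$ and $x=\varpi$. Over the connected scheme $\Spec R[1/2]$ it is constant, so a Lagrangian of $H^1(L,V)$ defines a section of $\cL$ there. Independence follows.

By \S\ref{charts}(i), an identity between orientations over $\cO$ may be checked on a single Lagrangian at the closed point. For (a) and (b), use reduced lattices and \eqref{form}. Dickson characters add in orthogonal sums, and the Dickson character of an induced module is the corestriction. Shapiro's isomorphism respects $Q$, because the Heisenberg group of an induced module is the pushout of the induced group along the trace.

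For (c), rescale a symplectic basis adapted to $N$ so that $\ov T=\ov N\oplus\ov N^*$. Then $\delta=0$. On $\Lambda=H^1(L,\ov N^*)$, the function $o_N$ has value $-h^0(L,\ov N)$, while $o_\res$ has value
\[
\bigl(2h^0(K,\ov N)-h^0(L,\ov N)\bigr)+h^1(K,\ov N^*)-h^0(K,\ov N)-h^0(K,\ov N^*).
\]
Here the bracket is the dimension of the kernel of restriction on $H^1(K,\ov N)$. By \eqref{EP} the two values differ by $gd_K$, as required.

For (d), the first summand of $\bI T=T\oplus T$ is a split Lagrangian and defines an orientation $o'$. It agrees with $o_\res$ on $0\oplus H^1(K,\ov T)$, so $\mathfrak o_T=o'+gd_K$. Finally, $o'(\Lambda_0\oplus\Lambda_0)=\frac12h^1(K,V)-h^0(K,V)=gd_K$.
\end{proof}

\begin{pp}[The invariant $\kappa$]\label{kappa}
Let $V$ be symplectic, and de Rham if $K$ is $2$-adic. Then $H^1_f(L,V)$ is Lagrangian \cite[Prop.~3.8]{BK90}, and we put
\[
\kappa(V)=\mathfrak o_V(H^1_f(L,V))\in\bZ/2.
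\]
Two symplectic forms on $V$ differ by a self-adjoint automorphism, and a polynomial square root of it is an isometry between them. So $\kappa(V)$ depends only on the isomorphism class of $V$. By Proposition \ref{props}, $\kappa$ is additive and invariant under induction.

Suppose that $V$ has a Lagrangian subrepresentation $N$. For archimedean $K$ this is automatic, and $\kappa(V)=h^0(L,N)$. For nonarchimedean $K$, assume that $V$ is potentially unramified if the residue characteristic is odd, and potentially crystalline if it is $2$. Then $N$ is a direct summand of $V$ for the inertia action, respectively after tensoring with $B_{\mathrm{cris}}$ and restricting to an open subgroup. Hence the preimage of $H^1_f(L,V)$ in $H^1(L,N)$ is $H^1_f(L,N)$, and
\begin{equation}\label{metab}
\kappa(V)=\dim H^1_f(L,N)-h^0(L,N)\equiv0.
\end{equation}
Indeed, the middle term is $0$, respectively $2\dim(D_{\mathrm{dR},K}(N)/\mathrm{Fil}^0)$, by \cite[Cor.~3.8.4]{BK90}.
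\end{pp}

\begin{prop}\label{global}
Let $F$ be a number field and $L$ a quadratic \'etale $F$-algebra. Let $V$ be a symplectic representation of $G_F$ over $\ov\bQ_2$ that is unramified almost everywhere and de Rham above $2$. Then
\[
\dim H^1_f(L,V)-h^0(L,V)\equiv\sum_v\kappa(V|_{G_{F_v}})\pmod2.
\]
\end{prop}

\begin{proof}
The sum is finite by \eqref{metab}. Both sides are additive and invariant under induction. By Solomon's induction theorem, an odd multiple of the trivial character of a finite group is an integral combination of permutation characters induced from $2$-hyperelementary subgroups. Apply this to the residual image $G$ of $G_F$ and tensor with $V$. This reduces us to the case when $G$ has a cyclic normal subgroup $G_0$ of odd order and $2$-power index. Choose a reduced lattice $T$. By \S\ref{latt}, $\ov T$ has an invariant refinement.

Write $\ov T=\ov T^{G_0}\oplus T_1$. The first summand is a trivial module, by semisimplicity, and $H^1(G',T_1)=0$ for $G_0\subset G'\subset G$. By the Chebotarev density theorem, everywhere locally trivial classes in $H^1(F,\ov T)$ and $H^1(L,\ov T)$ therefore vanish. Choose a finite set $S$ containing the places above $2\infty$ and those ramified in $V$ or $L$. If $S$ is large, then localization at $S$ is injective on $H^1(G_{F,S},\ov T)$ and on $H^1(G_{F,S},\bI\ov T)$. By Poitou--Tate duality, the same then holds for $H^2$.

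For a Heisenberg family $W$ of $G_{F,S}$-modules over $\cO$ or $k[u]$, let $o_F$ be the function \eqref{of} attached to the localization map from the global cohomology complex. By reciprocity, $\sum_{v\in S}Q_v$ vanishes on global cocycles. By Poitou--Tate duality, the image of $H^1$ at a closed point is Lagrangian. So Lemma \ref{inj} shows that $o_F$ is an orientation for $W=\bI T$. The proposition says that $o_F=\sum_{v\in S}\mathfrak o_{T,v}$, and we may check this modulo $\varpi$. Since $\sum_vd_{F_v}=2[F:\bQ]$ and $\sum_v(\chi,\delta)_v=0$, formula \eqref{form} reduces the claim to
\[
o_F=\sum_{v\in S}o_{\res,v}\qquad\text{for }W=\bI\ov T.
\]

Apply \S\ref{rees} to the diagonal $N=\ov T\subset W$, obtaining a global family $W^\sharp$ over $k[u]$. Its fiber at $u=0$ is $N\oplus N^*\simeq\ov T^2$, so Lemma \ref{inj} applies again. The difference of the two sides is thus constant near $u=0$, and for $u\neq0$ it is the difference for $W$. At $u=0$, evaluate on $\bigoplus_vH^1(F_v,N)$. The required identity becomes
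\[
h^1(G_{F,S},N)-h^0(F,N)-h^0(F,N^*)\equiv\sum_{v\in S}\bigl(h^1(F_v,N)-h^0(F_v,N)\bigr).
\]
This is the Greenberg--Wiles formula modulo $2$, because the dual Selmer group vanishes by the choice of $S$.
\end{proof}

\section{Root numbers and the Bloch--Kato subspace}\label{roots}

The aim of this section is to identify $(-1)^{\kappa}$ with the root number over $L$. Until Theorem \ref{local}, the field $K$ is nonarchimedean.

\begin{pp}[Good representations]\label{good}
Call a symplectic $V$ \emph{good} if the residue characteristic is odd and $V$ is potentially unramified, or if $K$ is $2$-adic and $V$ is potentially crystalline with Hodge--Tate weights in $\{0,1\}$. Let $\sigma_V$ be the associated representation of $W_K$.

If $N\subset V$ is a maximal isotropic subrepresentation, then $N^\perp$ is a Lagrangian in $V\perp(N^\perp/N)$, where the second form is negated. By \eqref{metab}, $\kappa(V)=\kappa(N^\perp/N)$. The representation $N^\perp/N$ is the sum of those irreducible symplectic constituents of $V$ that have odd multiplicity. In particular, for good $V$, the invariant $\kappa(V)$ depends only on the semisimplification of $V$.
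\end{pp}

\begin{pp}[Input from integral $p$-adic Hodge theory]\label{EG}
Let $K$ be $2$-adic and let $M/K$ be a finite Galois extension that splits $L$. Say that a representation is \emph{of type $M$} if it becomes crystalline over $M$ and has Hodge--Tate weights in $\{0,1\}$. Such representations correspond, contravariantly, to weakly admissible filtered $(\varphi,\Gal(M/K))$-modules with jumps in $\{0,1\}$ \cite{CF00}. We use three results of Emerton and Gee.
\begin{enumerate}[label=(\roman*)]
\item For an \'etale $(\varphi,\Gamma)$-module over a coefficient ring, the $\ov\bZ_2$-points at which it is of type $M$ are the $\ov\bZ_2$-points of a closed subscheme \cite[Thm.~4.8.12]{EG23}.
\item Isomorphisms between two \'etale $(\varphi,\Gamma)$-modules over a coefficient ring are represented by a coefficient ring. This expresses that the diagonal of their moduli stack is affine and of finite presentation \cite[Ch.~3]{EG23}.
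\item For each $n$ there are a reduced $\cO$-flat coefficient ring $R$, an \'etale $(\varphi,\Gamma)$-module $T$ over $R$, and a filtered $(\varphi,\Gal(M/K))$-module $D$ over $R[1/2]$ with the following properties. At every $\ov\bZ_2$-point $x$, the representation $T_x[1/2]$ is of type $M$ with filtered module $D_x$. Every stable lattice of rank $n$ and type $M$ is some $T_x$.
\end{enumerate}
For (iii), take a smooth affine cover of the flat part of the stack of potentially crystalline Breuil--Kisin--Fargues modules of height at most $1$, and pass to the reduced quotient. This stack is $2$-adic and of finite type \cite[\S\S4.5, 4.8]{EG23}. The Frobenius, the Galois action, and the filtration on $D$ are constructed in \cite[\S\S4.6--4.7]{EG23}; see also the period morphism of \cite[\S5]{PR09}.
\end{pp}

\begin{prop}\label{rigid}
In the setting of \S\ref{EG}, let $D'$ be a filtered $(\varphi,\Gal(M/K))$-module over a connected affinoid $S$. Suppose that for every classical point $s$, the fiber $D'_s$ corresponds to a good representation $V_s$. Then $\kappa(V_s)$ is independent of $s$.
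\end{prop}

\begin{proof}
Take $R$, $T$, and $D$ as in (iii). Using (ii), replace $R$ by the reduced flat quotient of the ring of skew isomorphisms $T\simeq T^*$. Now $T$ is symplectic, and it specializes to every self-dual lattice of type $M$ and of the relevant rank. Write $V_x=T_x[1/2]$.

\emph{Step 1: $\kappa(V_x)$ is constant on each connected component of $\Spec R[1/2]$.} Over the $2$-adic completion of the cocycle scheme $Z^1$ of $\bI T$ there is a universal extension of the trivial family by $\bI T$. At a $\ov\bZ_2$-point, it is of type $M$ exactly when its class lies in $H^1_f(L,V_x)$. By (i), these points form the zero set of an ideal. They are stable under scaling of the cocycle, so they are also the common zeros of the homogeneous components of the elements of this ideal. We obtain a closed algebraic cone in $Z^1_{R[1/2]}$ whose fiber at each closed point is the preimage of $H^1_f(L,V_x)$.

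The Lagrangians contained in this cone form a closed subset of $\cL(\bI T)_{R[1/2]}$. It is proper over the Jacobson scheme $\Spec R[1/2]$, with exactly one geometric point above each closed point, so it has the same connected components as the base. Since $\mathfrak o_T$ is locally constant, the assertion follows. Thus the affinoid of $R[1/2]$ is a disjoint union of affinoids $U_0$ and $U_1$, with $\kappa=i$ on $U_i$.

\emph{Step 2: comparison with $S$.} In the spectrum of the affinoid algebra of $U_i\times S$, the locus where $D$ and $D'$ are geometrically isomorphic is constructible, by Chevalley's theorem. Let $Z_i$ be its Zariski closure. We claim that $\kappa(V_s)=i$ at every classical point $(x,s)$ of $Z_i$.

Choose a curve through $(x,s)$ whose generic point lies in the constructible locus (if $(x,s)$ itself lies in it, there is nothing to prove). Completing its normalization gives an $E[[t]]$-point, with $E/\bQ_2$ finite, over which $D[1/t]\simeq D'[1/t]$. So there are morphisms $D\to D'$ and $D'\to D$ over $E[[t]]$ whose composites are a power of $t$. The reductions of $D$ and $D'$ modulo $t^m$ are successive extensions of weakly admissible modules, hence are weakly admissible. In the limit they give Galois representations on free $E[[t]]$-modules that become isomorphic after inverting $t$. These have equal traces, so $V_x$ and $V_s$ have the same semisimplification. The claim follows from \S\ref{good}.

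\emph{Step 3: connectedness.} The images of the Berkovich spaces of $Z_0$ and $Z_1$ in that of $S$ are compact. They cover the classical points, because each $V_s$ has a self-dual lattice. Classical points are dense, so they cover $S$. If they met, the affinoid $Z_0\times_SZ_1$ would be nonempty and would have a classical point, contradicting Step 2. Hence one of the two images is empty.
\end{proof}

\begin{prop}\label{weil}
Assume that $K\neq\bQ_2$. For every irreducible symplectic representation $\rho$ of $W_K$ there is a good $V_\rho$ with $\sigma_{V_\rho}\simeq\rho$. If $V$ is good and $\sigma_V$ is semisimple, and $m_\rho$ denotes the multiplicity of $\rho$ in $\sigma_V$, then
\[
\kappa(V)=\sum_\rho m_\rho\,\kappa(V_\rho).
\]
\end{prop}

\begin{proof}
Each $\rho$ is a representation with finite image, twisted by a square root of the unramified character attached to the Tate twist. In odd residue characteristic it therefore extends to $G_K$, and \S\ref{good} gives the formula.

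Let $K$ be $2$-adic. After enlarging the coefficients, representations of $W_K$ that are unramified over $M$ are equivalent to $(\varphi,\Gal(M/K))$-modules $D$. A good $V$ amounts to a symplectic $D$ with a Lagrangian $\mathrm{Fil}_j$ for each embedding $j\colon K\to\ov\bQ_2$, subject to
\begin{equation}\label{wa}
\sum_j\dim(\mathrm{Fil}_j\cap D_{1,j})\le[K:\bQ_2]\cdot\rk D_1\cdot\operatorname{slope}D_1
\end{equation}
for every subobject $D_1\subset D$. All slopes then lie in $[0,1]$. If $D$ is irreducible, any choice of Lagrangians works, and this gives $V_\rho$.

For fixed $D$, the subobjects form a projective scheme on which the slope is locally constant. So \eqref{wa} defines a Zariski open subset of a product of Lagrangian Grassmannians. Any two of its classical points lie on a line in a common affine cell. They are therefore joined inside the open subset by a closed disc with finitely many small open discs removed. By Proposition \ref{rigid}, $\kappa(V)$ depends only on $D$.

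A semisimple symplectic $D$ is an orthogonal sum of irreducible symplectic objects and of objects $W\oplus W^*$, where $W$ is irreducible, not symplectic, and of slope $s\le1/2$. It remains to find an admissible Lagrangian filtration on $W\oplus W^*$ for which $\kappa=0$.

Let $\mathrm{Fil}_j$ be the graph of an invertible symmetric map $b_j\colon W_j\to W^*_j$. If $W\simeq W^*$, this self-duality is symmetric and we view the $b_j$ as endomorphisms. In that case we choose them so that all their eigenvalues, taken together, are distinct. Use this filtration on $W_\alpha\oplus W_\alpha^*$ for all unramified twists $W_\alpha$ of slope in $[0,s]$. The parameters $\alpha$ form a closed annulus. Remove small open discs around the finitely many $\alpha\ne1$ with $W_\alpha\simeq W_\alpha^*$, and call the resulting connected affinoid $S$.

On $S$, the only proper nonzero subobjects are $W_\alpha$ and $W_\alpha^*$, which meet the filtration trivially, and, if $\alpha=1$ and $W\simeq W^*$, the graphs of scalars. For such a graph, the left side of \eqref{wa} is at most $1$. The right side is at least $1$, since the slope is $1/2$ and $K\ne\bQ_2$. So Proposition \ref{rigid} applies to $S$. At a point where $W_\alpha$ has slope $0$, it is a weakly admissible Lagrangian subobject, and there $\kappa=0$ by \eqref{metab}.
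\end{proof}

\begin{prop}\label{goodroot}
If $V$ is good and $\sigma_V$ is semisimple, then $(-1)^{\kappa(V)}=w(\sigma_V|_{W_L})$. For split $L$, the right side means $w(\sigma_V)^2=1$.
\end{prop}

\begin{proof}
The split case is Proposition \ref{props}(d), so let $L$ be a field. Both sides are multiplicative in $V$. Both equal $1$ if $V$ has a Lagrangian subrepresentation, because
\[
w((\rho\oplus\rho^*)|_{W_L})=\det\rho\,(\Norm_{L/K}(-1))=1
\]
for every $\rho$. Both are also invariant under induction from a finite extension $K'/K$. For the root number, the discrepancy is an even power of a Langlands constant whose square is $\det(\Ind_{K'}^K1)(\Norm_{L/K}(-1))=1$.

If $K'/K$ is the unramified cubic extension, then $\Ind(V|_{G_{K'}})\simeq V\oplus V\eta\oplus(V\eta)^*$ for a cubic character $\eta$. So we may assume that $K\ne\bQ_2$. By Proposition \ref{weil}, both sides then depend only on the numbers $m_\rho\bmod2$. By Martinet's induction theorem \cite[Part III]{Mar77}, every symplectic character of a finite group is an integral combination of characters $\phi+\ov\phi$ and of characters induced from irreducible symplectic characters of degree $2$. It therefore suffices, for each $K\ne\bQ_2$ and each irreducible symplectic $\rho$ of dimension $2$, to prove the formula for one good $V$ with $\sigma_V\simeq\rho$.

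Choose a totally real field $F$ with $F_{v_0}=K$, and an odd finite place $v_1\ne v_0$. There is a Hilbert newform $\pi$ of parallel weight $2$ and trivial central character that is Steinberg at $v_1$ and has the supercuspidal component corresponding to $\rho$ at $v_0$. Indeed, take a totally definite quaternion algebra ramified at $v_0$ and $v_1$. Its projective unit groups at these places are compact, and their product acts freely on the adelic quotient if the level elsewhere is small. So every irreducible representation of this product occurs, and the Jacquet--Langlands correspondence gives $\pi$. Let $V_\pi$ be the associated symplectic $2$-adic representation. It satisfies local--global compatibility at all finite places \cite{Car86,Sai09}.

Let $S$ consist of the places above $2\infty$ and the places where $\pi$ ramifies. We seek quadratic characters $\eta_1,\eta_2$ of $F$ that are trivial on $S\setminus\{v_0,v_1\}$ and unramified at $v_1$, with
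\[
\eta_{1,v_0}=1,\qquad\eta_{2,v_0}=\chi,\qquad L(1/2,\pi\otimes\eta_i)\neq0.
\]
The sign of $\pi\otimes\eta_i$ depends only on the components of $\eta_i$ in $S$. The two unramified choices at $v_1$ give opposite signs, so we can make it $+1$. By Friedberg and Hoffstein \cite[Thm.~B]{FH95}, a class of quadratic twists with prescribed components in $S$ and sign $+1$ contains a twist with nonzero central value. This gives the $\eta_i$. The conductor of $\pi\otimes\eta_i$ has exponent $1$ at $v_1$. So, by Zhang \cite[Thm.~A]{Zha01}, the associated abelian variety has finite Mordell--Weil and Shafarevich--Tate groups, and $H^1_f(F,V_\pi\otimes\eta_i)=0$.

Put $V=V_\pi\otimes\eta_1$, and let $F'/F$ be cut out by $\eta_1\eta_2$. Then $H^1_f(F',V)=0$, and the global root number over $F'$ is $1$. By Proposition \ref{global}, it is enough to match $(-1)^\kappa$ with the root number over $F'_v$ at each $v\ne v_0$. At places of $S\setminus\{v_0,v_1\}$, the algebra $F'_v$ is split and both equal $1$. Outside $S$, the representation is potentially unramified with a stable line, and again both equal $1$. At $v_1$, it is a nonsplit extension of an unramified character $Y$ of order at most $2$ by $Y(1)$. Here $H^1(F'_{v_1},V)=0$, so Proposition \ref{props}(c) gives $\kappa=h^1(F'_{v_1},Y(1))=h^0(F'_{v_1},Y)$. This matches the root number of a Steinberg representation.
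\end{proof}

\begin{thm}\label{local}
For every abelian variety $A$ over a local field $K$ of characteristic $0$,
\[
w(A_L)=(-1)^{\kappa(V_2A)}.
\]
\end{thm}

\begin{proof}
Any polarization makes $V=V_2A$ symplectic. For split $L$ both sides are $1$, and for $L/K=\bC/\bR$ both are $(-1)^{\dim A}$. So let $K$ be nonarchimedean and let $L$ be a field.

Raynaud uniformization gives a filtration $N^\perp\subset N\subset V$ with graded pieces $Y^*$, $V_0$, and $Y$. Here $Y$ has finite image and is defined over $\bQ$, and $V_0=V_2A_0$ for an abelian variety $A_0$ with potentially good reduction. Up to an unramified twist, the Weil--Deligne representation of $A$ is the sum of the Weil representation $\sigma_0$ of $A_0$ and of $Y\otimes\mathrm{sp}(2)$ \cite[\S1]{Sab07}. As $\det Y(\Norm_{L/K}(-1))=1$, we obtain
\begin{equation}\label{wss}
w(A_L)=w(\sigma_0|_{W_L})\cdot(-1)^{h^0(L,Y)}.
\end{equation}
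This formula holds in positive characteristic as well. The Weil group acts through quasi-isogenies of the reduction of $A_0$. Hence $\sigma_0$ is semisimple and is isomorphic to $\sigma_{V_0}$, also when $K$ is $2$-adic. By Proposition \ref{goodroot}, it remains to prove that $\kappa(V)+\kappa(V_0)\equiv h^0(L,Y)$.

Apply Proposition \ref{props}(c) to the Lagrangian $N\subset V\perp V_0$, with the second form negated. Note that $N^*$ is an extension of $Y$ by $V_0$. In odd residue characteristic, $V$ and $V_0$ have no cohomology over $L$, so
\[
\kappa(V)+\kappa(V_0)=h^1(L,N)-h^0(L,N)=h^0(L,N^*)=h^0(L,Y).
\]
For $2$-adic $K$, we have $H^1_f=H^1_g$ for $V$ and $V_0$ \cite[Ex.~3.11]{BK90}. Since $N\otimes B_{\mathrm{dR}}$ is a direct summand of $V\otimes B_{\mathrm{dR}}$, the relevant subspace of $H^1(L,N)$ is $H^1_g(L,N)$. By \cite[\S3.8]{BK90},
\[
\dim H^1_g(L,N)-h^0(L,N)=2\dim(D_{\mathrm{dR},K}(N)/\mathrm{Fil}^0)+\dim D_{\mathrm{cris},L}(N^*)^{\varphi=1}.
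\]
The representation $N^*$ is potentially crystalline with Weil representation $\sigma_0\oplus Y$, and $\sigma_0$ is pure of nonzero weight. So the last term is $h^0(L,Y)$.
\end{proof}

\begin{thm}\label{parity}
For an abelian variety $A$ over a number field $F$ and a quadratic extension $L/F$, one has $(-1)^{\rk_2(A/L)}=w(A_L)$.
\end{thm}

\begin{proof}
We have $\rk_2(A/L)=\dim H^1_f(L,V_2A)$ and $h^0(L,V_2A)=0$. Now use Proposition \ref{global} and Theorem \ref{local}.
\end{proof}

\section{The discriminant and the case of number fields}\label{glob}

In this section we construct $\mu$, relate $\Delta$ to the Cassels--Tate pairing, and prove \eqref{KT} for abelian varieties that come from number fields. We abbreviate $i(A,L/K)=\dim_{\bF_2}(A(K)/\Norm_{L/K}A(L))$.

\begin{pp}[Construction of $\mu$]\label{mu}
Perform the constructions of \S\ref{disc} over the moduli stack $\cA_g$ of principally polarized abelian schemes over $\bZ$. If $\theta$ is a symmetric point of $X$, meaning that $\ov\theta=\theta$, then $\Theta_{\theta+a}\simeq\Theta_\theta\otimes\theta|_a$ and $(\theta|_a)^2\simeq\cP_{a,a}$. Hence
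\begin{equation}\label{NP}
\cN_{\theta+a,\,\theta+b}\simeq\cP_{a,b}^{2}\otimes\cN_{\theta,\theta}.
\end{equation}
So $\cN_{P,P'}\otimes\cN_{P,\ov{P'}}$ is trivial on the geometric fibers of $X\times X\to\cA_g$, and it is the pullback of a line bundle $\cM_g$ on $\cA_g$.

We claim that $\cM_g$ is trivial. The fibers of $\cA_g\to\Spec\bZ$ are integral \cite[IV.5]{FC90}, so it suffices to work over $\bQ$. On the finite \'etale cover given by symmetric points, $\cM_g$ becomes $(H^0(A,\theta)^2\otimes\omega)^{-4}$. This is torsion by the key formula \cite[I.5.1]{FC90}, so $\cM_g$ is torsion over $\bQ$. For $g\ge3$, the group $\mathrm{Sp}_{2g}(\bZ)$ is perfect. Then $H^1(\cA_{g,\bQ},\mu_m)=H^1(\bQ,\mu_m)$ for all $m$, so $\Pic(\cA_{g,\bQ})$ is torsion free, which proves the claim. For $g\le2$, take the product with a fixed principally polarized threefold over $\bQ$.

The only units on a product of stacks $\cA_g$ are $\pm1$, so a trivialization $\mu$ of $\cM_g$ is unique up to sign. For $g=1$, the point $\theta=\cO(0)\otimes\omega$ identifies $\cM_1$ with $\omega^{-12}$, and we let $\mu$ be the discriminant modular form. For general $g$, we fix the sign by requiring that $\mu$ be the product of the discriminants on $\cA_1^g$. Then $\mu$ is multiplicative in products. It is also invariant under interchanging $P'$ and $\ov{P'}$, since this can be checked at a symmetric $P'$. Consequently $\Delta$ lies in $K^\times$.
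\end{pp}

Over a $\bZ[1/2]$-scheme, symmetric points $\theta$ of $X$ correspond to refinements $q_\theta$ of the Weil pairing on $A[2]$. The following lemma is a form of the classical description of the theta multiplier; compare \cite{Can20}.

\begin{lem}\label{dickson}
For $(A,\lambda,\theta)$ over a $\bZ[1/2]$-scheme, the double cover $\{n\in\cN_{\theta,\theta}:\mu(n\otimes n)=1\}$ is the one given by the Dickson character of $A[2]$.
\end{lem}

\begin{proof}
Under \eqref{NP}, $\mu$ is the product of its value at $(\theta,\theta)$ and of the square of the natural trivialization of $\cP_{a,b}\otimes\cP_{a,-b}$. So the first cover does not depend on the symmetric point, and neither does the second. For an elliptic curve, both are obtained by adjoining a square root of the discriminant. Both are multiplicative in products. We may therefore assume that $g\ge3$, and we know that their difference is trivial on products of elliptic curves.

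Consider the universal case. A component of the complex moduli stack has as fundamental group the stabilizer of $q_\theta$ in $\mathrm{Sp}_{2g}(\bZ)$. The level $2$ subgroup is generated by squares of transvections in primitive vectors, and $\mathrm O(q_\theta)$ is generated by transvections because $g\ge3$. So the stabilizer is generated by elements that each lie in $\mathrm{SL}_2(\bZ)^g$ for a suitable symplectic basis. These come from loops in families of products of elliptic curves, so the difference is geometrically trivial.

The two components, even and odd, are defined over $\bQ$. Each contains a product of elliptic curves over $\bQ$ with rational $2$-torsion. Hence the difference is trivial over $\bQ$, and by normality it is trivial over $\bZ[1/2]$.
\end{proof}

\begin{lem}\label{goodred}
If $K$ has odd residue characteristic and $A$ has good reduction, then \eqref{KT} holds for some choice of $P$ and $P'$.
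\end{lem}

\begin{proof}
The Frobenius $\phi$ preserves some refinement of the Weil pairing on $A[2]$. Indeed, for any refinement $q$, the linear form $q\circ\phi-q$ vanishes on $\ker(\phi-1)$. So it equals $l\circ(\phi-1)$ for a linear form $l$, and $q-l$ is invariant. Thus there is a symmetric $\theta\in X(\cO_K)$. Take $P=P'=\theta$ and a generator $n$ over $\cO_K$, so that $\Delta$ is a unit.

We have $w(A_L)=1$. If $L/K$ is unramified, then the norm is surjective and $\chi(\Delta)=1$. If it is ramified, then the cokernel of the norm is $A(\bF)/2A(\bF)$, where $\bF$ is the residue field. Its dimension is $\dim A[2]^\phi$, and $\chi(\Delta)=(-1)^{\dim A[2]^\phi}$ by Lemma \ref{dickson}.
\end{proof}

\begin{prop}\label{kramer}
Let $A$ be a principally polarized abelian variety over a number field $F$, and let $L/F$ be a quadratic extension with character $\chi$. At each place $v$ that does not split in $L$, form $\Delta_v$ from any choice of $P_v$ and $P'_v$. Then
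\[
(-1)^{\rk_2(A/L)}=\prod_{v\textup{ nonsplit}}\chi_v(\Delta_v)\cdot(-1)^{i(A,L_v/F_v)}.
\]
\end{prop}

\begin{proof}
Let $A^\chi$ be the quadratic twist and $X^\chi$ its torsor, which is the twist of $X$ by the involution $P\mapsto\ov P$. By \cite[Thm.~10.12]{Mor19},
\[
\dim\Sel_2(A/F)+\dim\Sel_2(A^\chi/F)\equiv\sum_{v\text{ nonsplit}}i(A,L_v/F_v)\pmod2.
\]
By \cite[Thm.~8]{PS99}, the $2$-torsion of $\Sha(A)$ modulo its divisible part has even dimension exactly when the Cassels--Tate pairing $\langle X,X\rangle\in\frac12\bZ/\bZ$ vanishes. The same holds for $A^\chi$. Also $A(F)[2]\simeq A^\chi(F)[2]$ and $\rk_2(A/L)=\rk_2(A/F)+\rk_2(A^\chi/F)$. So it suffices to prove that
\begin{equation}\label{CT}
\sum_{v\text{ nonsplit}}\inv_v(\chi_v\cup\Delta_v)=\langle X,X\rangle+\langle X^\chi,X^\chi\rangle.
\end{equation}

Put $Z=X\times X^\chi$. Then $\cN$ is a line bundle on $Z_L$, and $\mu$ trivializes its norm to $Z$. For local generators $n$ of $\cN$, the quaternion algebras $\chi\cup\mu(n\otimes\tau n)$ define a class $\mathcal B\in\mathrm{Br}(Z)$. Its value at $(P_v,P'_v)$ is $\chi_v\cup\Delta_v$, and it vanishes at split places. Its image in $H^1(F,\Pic Z_{\ov F})$ is represented by the cocycle that sends $\sigma$ to $[\cN]$ if $\chi(\sigma)=-1$ and to $0$ otherwise.

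Choose a symmetric $\theta\in X(\ov F)$ and use it to identify $Z_{\ov F}$ with $A_{\ov F}^2$. The cocycle $c_\sigma=\sigma\theta-\theta\in A[2]$ represents both $X$ and $X^\chi$. By \eqref{NP}, $[\cN]=2[\cP]$. The conjugate of $\cP$ by $\sigma$ has fiber $\cP_{a-c_\sigma,\,b-c_\sigma}^{\chi(\sigma)}$ at $(a,b)$, so
\[
\sigma[\cP]-[\cP]=(\chi(\sigma)-1)[\cP]+(\lambda c_\sigma,\lambda c_\sigma).
\]
Thus the image of $\mathcal B$ comes from the class $b=(\lambda X,\lambda X^\chi)\in\Sha(\Pic^0Z)$. By the homogeneous space definition of the Cassels--Tate pairing \cite[\S12]{PS99}, the sum of the invariants of $\mathcal B$ at any adelic point is $\pm\langle Z,b\rangle$. This is \eqref{CT}.
\end{proof}

\begin{prop}\label{alg}
The formula \eqref{KT} holds if $K=F_{v_0}$ is a completion of a number field $F$ and $(A,\lambda)$ is defined over $F$.
\end{prop}

\begin{proof}
Choose a quadratic extension of $F$ with completion $L$ at $v_0$, in which all other places above $2\infty$ and all other places of bad reduction split. At the nonsplit places $v\neq v_0$, choose $P_v$ and $P'_v$ as in Lemma \ref{goodred}. Comparing Proposition \ref{kramer} with Theorem \ref{parity} leaves exactly \eqref{KT} at $v_0$.
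\end{proof}

\section{Reduction of the general case to the case of number fields}\label{approx}

Two approximations remain: from characteristic $0$ local fields to number fields, and from positive characteristic to characteristic $0$. The second follows the plan of \cite{CI16}. Since Weierstrass equations and Tate's algorithm are not available, we control the terms of \eqref{KT} by Hensel's lemma in an ultraproduct.

\begin{pp}[A henselian ring with residue field $K$]\label{ultra}
If $\operatorname{char}K=0$, put $K_n=K$ for $n\ge1$. If $K=\bF((t))$ has characteristic $p$, put $K_n=W(\bF)[1/p](t_n)$, where $t_n^n=p$, with the absolute value for which $|t_n|=|t|$. Fix a nonprincipal ultrafilter; ``almost all $n$'' refers to it. Let $\fR$ be the ring of classes of bounded sequences in the ultraproduct of the $K_n$.

The ring $\fR$ is a henselian valuation ring: it is a localization of the ultraproduct of the $\cO_{K_n}$ or, for $K=\bR$, a convex subring of a real closed field. Its residue field is $K$. In characteristic $0$ the residue map is the limit. In characteristic $p$ it comes from the isomorphisms of finite rings $\cO_{K_n}/t_n^m\simeq\cO_K/t^m$ for $n\ge m$.

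A finite Galois extension $M/K$ lifts to a finite \'etale $\fR$-algebra. The generic fiber of this lift is the ultraproduct of Galois extensions $M_n/K_n$ with the same group. In characteristic $0$ we have $M_n=M$. In characteristic $p$, the lift is the unique valuation ring above $\fR$, so it consists of the bounded sequences. Its residue map identifies the ultraproduct of the rings $\cO_{M_n}/t_n^m$ with the finite ring $\cO_M/t^m$. Hence, for each $m$ and almost all $n$, there is a Galois equivariant isomorphism
\begin{equation}\label{close}
\cO_{M_n}/t_n^m\simeq\cO_M/t^m,
\end{equation}
compatible with subextensions.
\end{pp}

\begin{lem}\label{transfer}
Suppose that data $(L,A,\lambda,P,P')$ over $K$ as in Theorem \ref{A} have been lifted to $\fR$. Write the generic fiber of the lift as the ultraproduct of data $(L_n,A_n,\lambda_n,P_n,P'_n)$ over the $K_n$. Then, for almost all $n$, each of the three terms of \eqref{KT} is the same for $A_n$ as for $A$.
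\end{lem}

\begin{proof}
We denote the lifts by the same letters.

\emph{The norm index.} By properness, $A(\fR)$ is the ultraproduct of the groups $A_n(K_n)$, and likewise over $L$. The norm $\mathrm{Res}_{L/\fR}A_L\to A$ is a smooth morphism, also in characteristic $2$. By Hensel's lemma, $A(\fR)\to A(K)$ is surjective, and a point is a norm exactly when its reduction is. So the ultraproduct of the norm cokernels of the $A_n$ is $A(K)/\Norm_{L/K}A(L)$. This group is finite, because the norm is open and $A(K)$ is compact. Hence the indices agree for almost all $n$.

\emph{The discriminant.} A generator of $\cN_{P,P'}$ gives an element $\Delta\in\fR^\times$ that specializes to all the discriminants in question. The same argument for $\mathbb G_m$ shows that it is a norm exactly when its reduction is.

\emph{The root number.} We may assume that $K$ is nonarchimedean, with residue field of order $q$. Fix a prime $\ell\nmid2q$, and put $M=L(A[\ell])$ and $g=\dim A$. For each $r$, the group scheme $A[\ell^r]$ is finite \'etale over $\fR$. So for almost all $n$, the Galois modules $A[\ell^r]$ and $A_n[\ell^r]$ correspond under \S\ref{ultra}. In particular, by Raynaud's criterion, $A$ and $A_n$ are semistable over $M$ and $M_n$. The semisimplifications of $V_\ell A$ and $V_\ell A_n$ are thus representations of one group $\mathcal W$, the common image of $W_K$ and $W_{K_n}$ in $\Gal(M/K)\times\bZ$.

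On an element of $\mathcal W$ of arithmetic Frobenius degree $j\ge0$, both traces are integers of absolute value at most $2gq^j$ \cite[IX, \S4]{SGA7}. They are congruent modulo $\ell^r$ for almost all $n$. Taking $r$ large, we see that for almost all $n$ they agree on the finitely many elements with $0\le j<4g$. The Cayley--Hamilton theorem, applied to a Frobenius element on the direct sum, shows that they agree on all of $\mathcal W$. So the semisimplifications are isomorphic. Their pieces $\sigma_0$ and $Y$ in \eqref{wss} are distinguished by weights, and hence are isomorphic too.

In characteristic $0$ this finishes the proof. In characteristic $p$, take $m$ large in \eqref{close}. Deligne's equivalence between extensions of close local fields is defined through these truncated rings \cite[\S3]{Del84}, so it matches $M/L$ with $M_n/L_n$, together with their Galois groups. The two representations $\sigma_0$, restricted to $W_L$ and $W_{L_n}$, therefore correspond under it. Corresponding representations have equal root numbers \cite[3.7.1]{Del84} (see also \cite[\S2]{CI16}), and \eqref{wss} gives the result.
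\end{proof}

\begin{thm}\label{main}
The formula \eqref{KT} holds for all principally polarized abelian varieties over all local fields.
\end{thm}

\begin{proof}
Suppose first that $\operatorname{char}K=0$, and let $K_0$ be the algebraic closure of $\bQ$ in $K$. The data $(L,A,\lambda,P,P')$ are the fiber at a point $s\in S(K)$ of a family over a smooth affine $K_0$-scheme $S$. \'Etale coordinates show that $S(K_0)$ is dense in $S(K)$. A sequence $s_n\in S(K_0)$ converging to $s$ defines a lift of $s$ to $\fR$. The fiber at $s_n$ is defined over a number field, which we may take to be dense in $K$, so it satisfies \eqref{KT} by Proposition \ref{alg}. Lemma \ref{transfer} gives \eqref{KT} for $A$.

Now suppose that $\operatorname{char}K=p$. Since $\fR$ is henselian, we can lift $L$, then $(A,\lambda)$ by the smoothness of $\cA_g$, and then $P$ and $P'$ by the smoothness of $X$ and $X^\chi$. The fields $K_n$ have characteristic $0$, so \eqref{KT} holds for the $A_n$. Lemma \ref{transfer} gives it for $A$.
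\end{proof}

\end{document}
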